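\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem*{theorema}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{criterion}{Catlin's Criterion}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\newcommand{\Real}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ddba}{\partial\bar{\partial}}

\begin{document}
\title{A Short Proof of Sharp Estimates for the\\
$\bar{\partial}$-Neumann Problem on\\ Regular Coordinate Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Catlin and Cho that a regular coordinate domain of multiplicity $m$
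satisfies a subelliptic estimate of order $\frac{1}{2m}$. The weights are obtained from a bound on the diameters
of connected sets and a partition of unity in the target of the defining map. The same argument gives the order
$\frac{1}{2m}$, conjectured by D'Angelo, for every domain $\Real z_{n+1}+\sum|g_j(z_1,\dots,z_n)|^2<0$ whose
holomorphic functions $g_j$ generate an ideal of finite multiplicity $m$.
\end{abstract}

\section{Introduction}

This paper concerns the order of subellipticity of the $\bar\partial$-Neumann problem on domains given by sums of
squares. Let $\Omega\subset\mathbb C^{n+1}$ be a smoothly bounded pseudoconvex domain with $0\in b\Omega$. A
subelliptic estimate of order $\epsilon$ holds at the origin if, for some neighborhood $U$ of the origin and some
constant $C$,
\begin{equation}\label{E:Sub}
|||\phi|||^2_{\epsilon}\leq C\left(\|\bar{\partial}\phi\|^2+\|\bar{\partial}^*\phi\|^2+\|\phi\|^2\right),
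\quad \phi\in\mathcal D^{0,1}(U).
\end{equation}
Here $|||\cdot|||_\epsilon$ is the tangential Sobolev norm, and $\mathcal D^{0,1}(U)$ consists of the smooth
$(0,1)$-forms in the domain of $\bar\partial^*$ that are supported in $U\cap\bar\Omega$. Catlin \cite{Ca83,Ca87}
proved that some positive $\epsilon$ is possible exactly when the origin is a point of finite type, but his
general lower bound for $\epsilon$ is very small.

A much better bound is expected in the following setting. Let $g=(g_1,\dots,g_N)$ be a holomorphic map defined
near $0\in\mathbb C^n$, with $g(0)=0$. We write $\Omega_g$ for any domain as above that has the defining function
\begin{equation}\label{E:r}
r(z,z_{n+1})=\Real z_{n+1}+|g(z)|^2
\end{equation}
near the origin. Let $I=(g_1,\dots,g_N)$ be the corresponding ideal in the ring $\mathcal O_n$ of holomorphic
germs at $0$, and let $m(I)=\dim_{\mathbb C}\mathcal O_n/I$ be its multiplicity.

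\begin{conjecture}[D'Angelo \cite{DA93}, as stated in \cite{CC08}]
If $m(I)<\infty$, then $\Omega_g$ satisfies \eqref{E:Sub} with $\epsilon=\frac1{2m(I)}$.
\end{conjecture}

Siu \cite{Si10} and Kim and Zaitsev \cite{KZ21} obtained effective, but much smaller, values of $\epsilon$ for
$\Omega_g$ by means of Kohn's multipliers. Dall'Ara and Mongodi \cite{DM23} determined the sharp order for a class
of homogeneous examples in dimension at most five.

A map $f=(f_1,\dots,f_n)$, holomorphic near $0\in\mathbb C^n$ with $f(0)=0$, is a \emph{triangular system} if each
$f_s$ depends only on $z_1,\dots,z_s$ and $f_s(0,\dots,0,z_s)$ vanishes to a finite order $m_s$ at $z_s=0$. In this
case $\Omega_f$ is called a \emph{regular coordinate domain}, and the multiplicity is $m_1\cdots m_n$. Our purpose
is to give a simple proof of the following result.

\begin{theorema}[Catlin and Cho \cite{CC08}]
If $f$ is a triangular system with orders $m_1,\dots,m_n$, then $\Omega_f$ satisfies \eqref{E:Sub} with
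$\epsilon=\frac1{2m_1\cdots m_n}$.
\end{theorema}

As shown in \cite{CC08}, the system $f_1=z_1^{m_1}$, $f_s=z_s^{m_s}-z_{s-1}$ $(s\ge2)$ admits no larger
$\epsilon$.

We know of two earlier proofs. Both rest, as ours does, on Catlin's criterion, which reduces \eqref{E:Sub} to the
construction of bounded plurisubharmonic functions with Hessian at least $c\delta^{-2\epsilon}$ in a boundary strip
of width $\delta$. Catlin and Cho attach a polydisc to each point by comparing Taylor coefficients. They sort the
points into finitely many types, prove that the polydiscs are stable within each type, estimate the derivatives of
$f$ on them, and apply a covering argument. Khanh and Zampieri \cite{KZ14} gave a much shorter proof. Their weight
is an explicit sum involving regularized logarithms of the derivatives $\partial_{z_s}^jf_s$, balanced by powers of
$\delta$ and $|\log\delta|$. Its Hessian is estimated by nested inductions, with cases according to the sizes of
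these derivatives and of the coordinates.

We localize instead in the target of $f$, using congruent cubes of size $\delta^{1/2}$. Every connected component
of the preimage of such a cube has diameter at most $\tau\approx\delta^{\epsilon}$ (Section \ref{S:diam}). If $p$
is a point of the component, then $|z-p|^2/\tau^2$ is bounded by $1$ there and has the required Hessian. We patch
these quadratic functions with cut-offs that are functions of $f$ (Section \ref{S:patch}). The errors are then
controlled by the Hessian of $|f|^2/\delta$, which the defining function supplies (Section \ref{S:strips}). The
shape of the components plays no role, and no lower bound on the derivatives of $f$ is needed.

Apart from Catlin's criterion, the only result quoted in the proof of the Main Theorem is the Weierstrass
preparation theorem. Triangularity enters only in the diameter bound. In Section \ref{S:general} we remove it in a
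few lines and obtain the Conjecture as stated above, of which we know no earlier proof.

Several ingredients have precedents. Weierstrass polynomials over a finite map are used to construct multipliers
in \cite{Si10,KZ21}. Covering a sublevel set of a polynomial by discs about its roots is classical, and
one-variable sublevel estimates are applied to subellipticity, by a different method, in \cite{DM23}. Patching with
cut-offs pulled back by a holomorphic map is a familiar device. Proposition \ref{P:patch} is close in spirit to
Sibony's qualitative principle \cite{Sib87} that $B$-regularity can be deduced from that of the image and the fibers
of such a map.

\section{Triangular Systems and Diameters of Connected Sets}\label{S:diam}

\begin{definition}
Let $m\geq1$. A holomorphic map $g$ from a neighborhood of $0\in\mathbb C^n$ to $\mathbb C^N$ has \emph{property}
$(D_m)$ if there are an open ball $B$ centered at $0$ and a constant $A>0$ such that $g$ is holomorphic near
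$\bar B$ and
\begin{equation}\label{E:D}
\diam E\leq A\,(\diam g(E))^{1/m}\quad\text{for every connected set } E\subset B.
\end{equation}
\end{definition}

\begin{proposition}\label{P:diam}
A triangular system $f$ has property $(D_m)$ with $m=m_1\cdots m_n$.
\end{proposition}

We treat one coordinate at a time, using the following lemma.

\begin{lemma}\label{L:roots}
Let $h$ be a holomorphic function and $a$ a holomorphic map into $\mathbb C^\ell$, both defined near
$0\in\mathbb C^n$, with $a(0)=0$. Suppose that $P(h(z),a(z))=0$ near $0$, where $P(\zeta,w)$ is a monic polynomial
of degree $k\geq 1$ in $\zeta$ whose coefficients are holomorphic near $w=0$. Then there are a ball $B$ centered
at $0$ and a constant $C$ such that
\[
\diam h(E)\leq C\,(\diam a(E))^{1/k}\quad\text{for every connected set } E\subset B.
\]
\end{lemma}

\begin{proof}
Take $B$ so small that $P(h,a)=0$ on $B$, $h$ is bounded on $B$, and the coefficients of $P$ are Lipschitz on a ball
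containing $a(B)$. Fix $p\in E$, and let $\zeta_1,\dots,\zeta_k$ be the roots of $P(\,\cdot\,,a(p))$. For $z\in E$,
\[
\prod_{j=1}^k|h(z)-\zeta_j|=\bigl|P(h(z),a(p))-P(h(z),a(z))\bigr|\leq C_0\diam a(E),
\]
where $C_0$ does not depend on $E$, $p$ or $z$. Hence $h(E)$ is covered by the $k$ closed discs with centers
$\zeta_j$ and radius $\eta=(C_0\diam a(E))^{1/k}$. Since $h(E)$ is connected, its orthogonal projection onto any
real line in $\mathbb C$ is an interval. This interval is covered by $k$ intervals of length $2\eta$. Therefore
$\diam h(E)\leq 2k\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:diam}]
The function $f_s(z_1,\dots,z_s)-w$ of $s+1$ variables vanishes to order $m_s$ at the origin along the $z_s$-axis.
By the Weierstrass preparation theorem, it is a unit times a monic polynomial of degree $m_s$ in $z_s$ with
coefficients holomorphic in $(z_1,\dots,z_{s-1},w)$. This polynomial vanishes when $w=f_s(z)$. Thus Lemma
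\ref{L:roots} applies with
\[
h=z_s,\qquad a=(z_1,\dots,z_{s-1},f_s),\qquad k=m_s.
\]
Choose $B$ and $C$ that work for all $s$, with $f$ holomorphic near $\bar B$ and $|f|\leq\frac12$ on $B$. For a
connected set $E\subset B$, put $d_s=\diam z_s(E)$ and $\sigma=\diam f(E)\leq1$. Then
\[
d_s\leq C\,(d_1+\dots+d_{s-1}+\sigma)^{1/m_s},\quad s=1,\dots,n.
\]
Since $\sigma\leq1$, induction on $s$ gives $d_s\leq C_s\sigma^{1/(m_1\cdots m_s)}\leq C_s\sigma^{1/m}$, with $C_s$
independent of $E$. Summing over $s$ proves \eqref{E:D}.
\end{proof}

\section{Patching Local Plurisubharmonic Functions}\label{S:patch}

\begin{notation}
For $L=\sum t_i\,\partial/\partial z_i$ with $t_i\in\mathbb C$, we write
\[
|L|^2=\sum_i|t_i|^2,\qquad |Lg|^2=\sum_j|Lg_j|^2,\qquad
\ddba u(L,\bar L)=\sum_{i,j}\frac{\partial^2u}{\partial z_i\partial\bar z_j}\,t_i\bar t_j .
\]
\end{notation}

\begin{proposition}\label{P:patch}
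Let $g$ have property $(D_m)$ on the ball $B$. There are constants $c,K>0$ such that for every $\delta>0$ there is
a smooth function $\psi_\delta:B\to[0,1]$ satisfying, for all $L$,
\begin{equation}\label{E:psi}
\ddba\psi_\delta(L,\bar L)+\frac K\delta\,|Lg|^2\geq c\,\delta^{-1/m}|L|^2\quad\text{on } B.
\end{equation}
\end{proposition}

\begin{proof}
Identify $\mathbb C^N$ with $\mathbb R^{2N}$, and let $Q=(-1,1)^{2N}$. Fix a nonnegative $\chi\in C_c^\infty(Q)$
whose translates by the lattice $\mathbb Z^{2N}$ have sum $1$. For $\nu\in\mathbb Z^{2N}$ set
\[
V_\nu=\{z\in B:\delta^{-1/2}g(z)-\nu\in Q\},\qquad \chi_\nu(z)=\chi\bigl(\delta^{-1/2}g(z)-\nu\bigr).
\]
The $\chi_\nu$ form a partition of unity on $B$ subordinate to the open sets $V_\nu$. Only finitely many $V_\nu$
are nonempty, and each point lies in at most $4^N$ of them.

Let $E$ be a connected component of $V_\nu$. Then $\diam g(E)\leq(8N\delta)^{1/2}$, so \eqref{E:D} gives
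\[
\diam E\leq\tau:=A\,(8N\delta)^{1/(2m)}.
\]
Choose any point $p_E\in E$, and define
\[
q_\nu(z)=\frac{|z-p_E|^2}{\tau^2},\quad z\in E.
\]
The components are open, so $q_\nu$ is smooth on $V_\nu$, and $0\leq q_\nu\leq1$. Since $\chi_\nu$ vanishes near
every point of $B\setminus V_\nu$, the product $\chi_\nu q_\nu$ extends by zero to a smooth function on $B$. Set
\[
\psi_\delta=\sum_\nu\chi_\nu q_\nu .
\]
Then $0\leq\psi_\delta\leq1$.

To estimate the Hessian at a point, put $x=|L|/\tau$ and $y=\delta^{-1/2}|Lg|$. On $V_\nu$ we have
\[
|Lq_\nu|\leq x,\qquad \ddba q_\nu(L,\bar L)=x^2.
\]
Because $g$ is holomorphic, the chain rule gives
\[
|L\chi_\nu|\leq M_0\,y,\qquad |\ddba\chi_\nu(L,\bar L)|\leq M_0\,y^2,
\]
where $M_0$ depends only on $\chi$. We sum over those $\nu$ for which $V_\nu$ contains the point. With $M=4^NM_0$,
we obtain
\begin{align*}
\ddba\psi_\delta(L,\bar L)
&=\sum_\nu\Bigl[\chi_\nu\,\ddba q_\nu(L,\bar L)+2\Real\bigl(L\chi_\nu\,\overline{Lq_\nu}\bigr)
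 +q_\nu\,\ddba\chi_\nu(L,\bar L)\Bigr]\\
&\geq x^2-2Mxy-My^2\\
&\geq\tfrac12x^2-(2M^2+M)\,y^2 .
\end{align*}
This is \eqref{E:psi} with $K=2M^2+M$ and $c=\frac12A^{-2}(8N)^{-1/m}$.
\end{proof}

\section{Plurisubharmonic Functions in Boundary Strips}\label{S:strips}

We use the following sufficient condition from \cite[Theorem 2.2]{Ca87}. This local form is also contained in the
main theorem of \cite{He07}, applied to $e^{\lambda_\delta}$.

\begin{criterion}
Let $\Omega\subset\mathbb C^{n+1}$ be a smoothly bounded pseudoconvex domain with defining function $r$ on a
neighborhood $W$ of $0\in b\Omega$, and let $0<\epsilon\leq\frac12$. Suppose there is $c_0>0$ such that, for all
small $\delta>0$, there is a smooth plurisubharmonic function $\lambda_\delta:W\cap\bar\Omega\to[0,1]$ with
\[
\ddba\lambda_\delta(L',\bar L')\geq c_0\,\delta^{-2\epsilon}|L'|^2
\quad\text{on } S_\delta=W\cap\{-\delta<r\leq0\}
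\]
for all $(1,0)$-vectors $L'$. Then \eqref{E:Sub} holds in some neighborhood $U$ of $0$.
\end{criterion}

\begin{theorem}\label{T:D}
If $g(0)=0$ and $g$ has property $(D_m)$, then $\Omega_g$ satisfies \eqref{E:Sub} with $\epsilon=\frac1{2m}$.
\end{theorem}

\begin{proof}
Let $W\subset B\times\mathbb C$ be a neighborhood of $0$ on which \eqref{E:r} defines $\Omega_g$, and let
$0<\delta<1$. Take $\psi_\delta$, $c$ and $K$ from Proposition \ref{P:patch}, and define
\[
u_\delta=\psi_\delta(z)+\frac{Kr}{\delta},\qquad
\lambda_\delta=\tfrac14\bigl(e^{u_\delta}+e^{r/\delta}\bigr).
\]
Where $r\leq0$ we have $0<\lambda_\delta\leq(e+1)/4<1$.

Write $L'=L+t_{n+1}\,\partial/\partial z_{n+1}$, where $L$ involves only the first $n$ variables. Then
$\ddba r(L',\bar L')=|Lg|^2\geq 0$, so \eqref{E:psi} says that
$\ddba u_\delta(L',\bar L')\geq c\,\delta^{-1/m}|L|^2$. For real $u$ we have
$\ddba e^u(L',\bar L')=e^u\bigl(\ddba u(L',\bar L')+|L'u|^2\bigr)$. Therefore
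\begin{equation}\label{E:lambda}
4\,\ddba\lambda_\delta(L',\bar L')\geq c\,e^{u_\delta}\delta^{-1/m}|L|^2+e^{r/\delta}\delta^{-2}|L'r|^2
\quad\text{on } W.
\end{equation}
In particular, $\lambda_\delta$ is plurisubharmonic.

On $S_\delta$ we have $u_\delta\geq-K$ and $r/\delta\geq-1$. Hence the right side of \eqref{E:lambda} is there at
least
\[
\min\{ce^{-K},e^{-1}\}\;\delta^{-1/m}\bigl(|L|^2+|L'r|^2\bigr).
\]
Finally, $t_{n+1}=2L'r-2L(|g|^2)$, and $|g|^2$ has bounded gradient on $B$. Thus
$|L'|^2\leq C(|L|^2+|L'r|^2)$ with $C$ independent of $\delta$, and Catlin's criterion applies with
$2\epsilon=1/m$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{P:diam}, Theorem \ref{T:D} applies to $g=f$ with $m=m_1\cdots m_n$.
\end{proof}

\section{General Sums of Squares}\label{S:general}

This section is not needed for the Main Theorem. We use the module form of the preparation theorem, that is, the
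Weierstrass finiteness theorem together with Nakayama's lemma (see \cite[Chapter I, \S1]{GLS07}). It states that
if $g(0)=0$ and the classes of $e_1,\dots,e_m\in\mathcal O_n$ span $\mathcal O_n/(g_1,\dots,g_N)$ over $\mathbb C$,
then every germ in $\mathcal O_n$ has the form $\sum_j(b_j\circ g)\,e_j$ with $b_j\in\mathcal O_N$.

\begin{theorem}\label{T:general}
Suppose that $g(0)=0$ and that $I=(g_1,\dots,g_N)$ has finite multiplicity $m$. Then $g$ has property $(D_m)$, and
$\Omega_g$ satisfies \eqref{E:Sub} with $\epsilon=\frac1{2m}$.
\end{theorem}

\begin{proof}
Choose germs $e_1=1,e_2,\dots,e_m$ whose classes form a basis of $\mathcal O_n/I$, and fix $s\in\{1,\dots,n\}$.
There is an $m\times m$ matrix $T=(T_{ij})$ over $\mathcal O_N$ such that, near $0$,
\[
z_s\,e_i(z)=\sum_{j=1}^mT_{ij}(g(z))\,e_j(z),\quad i=1,\dots,m.
\]
Since $e_1=1$, the vector $(e_1(z),\dots,e_m(z))$ is nonzero, so $z_s$ is an eigenvalue of $T(g(z))$. Apply Lemma
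\ref{L:roots} with $h=z_s$, $a=g$ and $P(\zeta,w)=\det(\zeta\,\mathrm{Id}-T(w))$. It gives
$\diam z_s(E)\leq C(\diam g(E))^{1/m}$ for all connected subsets $E$ of a small ball. Summing over $s$ proves
$(D_m)$, and the estimate follows from Theorem \ref{T:D}.
\end{proof}

\begin{remark}\label{R:only}
The proof of Theorem \ref{T:D} uses the form of $r$ only through the relations
$\ddba r(L',\bar L')\geq|Lg|^2$ and $L'r=\frac12t_{n+1}+O(|L|)$.
\end{remark}

Theorem \ref{T:general} and Remark \ref{R:only} give the following comparison result, which is stated in
\cite{CC08} for triangular systems.

\begin{corollary}
Let $g$ and $m$ be as in Theorem \ref{T:general}. Let $\rho$ be a smooth real function near $0\in\mathbb C^n$ such
that $\rho(0)=0$ and $\rho-|g|^2$ is plurisubharmonic. Then every smoothly bounded pseudoconvex domain given near
the origin by $\Real z_{n+1}+\rho(z)<0$ satisfies \eqref{E:Sub} with $\epsilon=\frac1{2m}$.
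\end{corollary}

\end{document}
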